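\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\overline{\partial}}

\begin{document}
\title{Approximation of currents by algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demailly's Hodge conjecture for positive currents states that on a projective manifold, a strongly positive closed current with rational class is a limit of effective cycles. It is known to be true in codimension one, and false when the dimension and the codimension are both at least two. We disprove it in the remaining case, that of curves. Counterexamples exist in every birational class of dimension at least $3$, on a Fano manifold, and on a complete intersection.

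We also prove a substitute, valid on every projective manifold: a positive closed current of bidimension $(1,1)$ with algebraic class is a difference $T^+-T^-$ of two limits of effective curves, with control of the masses. In general $T^-$ cannot be chosen smooth.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$, and let $T$ be a strongly positive closed current of bidimension $(p,p)$ on $X$. We ask when $T$ is a weak limit of effective algebraic cycles with real coefficients. For this, the class of $T$ must be a real combination of rational Hodge classes. The statement that this condition is also sufficient was introduced by Demailly \cite{De1} in 1982, and is denoted by $HC^+$.

Demailly proved $HC^+$ for $p=n-1$, and showed that $HC^+$ implies the Hodge conjecture. Babaee and Huh \cite{BH} found a counterexample with $(n,p)=(4,2)$, and Adiprasito and Babaee \cite{AB} found one whenever $2\leq p\leq n-2$. These examples violate the Hodge index theorem, which says nothing about curves, and they leave open the case $p=1$, $n\geq 3$. In that case no obstruction can be seen on the class of $T$: the Hodge conjecture is true for curves, and by Kleiman's criterion the class of $T$ is a limit of effective classes.

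Our idea comes from Truong's work \cite{Tr} on pulling back currents by meromorphic maps. There one approximates a current with bounded masses, pulls back the approximation, and takes the limit. The limit is known outside an exceptional set, and its cohomology class is known too. This determines the class of the part carried by the exceptional set, and that class can be negative. If so, the approximation could not have been positive. In \cite[Section 4]{Tr} this is applied to approximation by smooth forms. We apply it to the strict transforms of curves, and find that curves which approximate certain currents must lie in a fixed surface $S$. The class of the current is then subject to a rationality condition in $S$, which the cohomology of $X$ does not detect.

In the positive direction we follow the definition of the pullback in \cite{Tr}, where a regularization of the diagonal is moved by duality from the current to the test form. The main results are these:

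- $HC^+$ is false for curves, already on the blowup of $\PP^3$ along a smooth curve.

- In dimension at least $4$, it remains false if one is allowed to add to $T$ any smooth positive closed form.

- It becomes true, on every projective manifold, if one allows a negative part whose mass is bounded by a multiple of the mass of $T$.

\subsection{Definitions}

We fix an embedding $X\subset \PP^N$. We let $dd^c=\frac{i}{2\pi}\partial\db$, and let $\omega$ be the restriction to $X$ of the Fubini--Study form $dd^c\log |x|^2$. Let $\cC(X)$ be the cone of positive closed currents of bidimension $(1,1)$ on $X$. In this bidimension, positive and strongly positive mean the same. For $T\in\cC(X)$, the mass is $\|T\|=\langle T,\omega\rangle$ and the class is $\{T\}\in H_2(X,\RR)\simeq H^{2n-2}(X,\RR)$. Weak convergence is written $\rightharpoonup$. The currents in $\cC(X)$ of mass at most a given constant form a compact metrizable set.

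Let $N_1(X)\subset H_2(X,\RR)$ and $N^1(X)\subset H^2(X,\RR)$ be the real vector spaces spanned by the classes of curves and of divisors. We call their elements algebraic. By the Lefschetz theorem on $(1,1)$ classes and the hard Lefschetz theorem, $N_1(X)=N^1(X)\cdot\{\omega\}^{n-2}$ for $n\geq 2$, and this is the real span of the rational classes of type $(n-1,n-1)$.

\begin{definition}
An effective curve is a finite sum $\sum \lambda_i[C_i]$, where $\lambda_i\geq 0$ and the $C_i\subset X$ are irreducible algebraic curves. A current is approximable if it is a weak limit of effective curves. The approximable currents form a closed convex cone $\cA(X)\subset\cC(X)$.
\end{definition}

Thus $HC^+$ for curves says: if $T\in\cC(X)$ and $\{T\}\in N_1(X)$, then $T\in\cA(X)$.

\subsection{Results}

Our main result is the following.

\begin{theorem}\label{ThmMain}
Let $Y$ be any projective manifold of dimension $n\geq 3$. There are a smooth curve $B\subset Y$ and, on the blowup $X$ of $Y$ along $B$, a current $T\in\cC(X)$ such that:

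i) $\{T\}$ is the class of a smooth algebraic curve, but $T$ is not approximable.

ii) If $n\geq 4$, then $T+\Omega$ is not approximable for any smooth $\Omega\in\cC(X)$.
\end{theorem}

It is deduced from the next criterion. If $S\subset X$ is a submanifold, we identify a current on $S$ with its direct image in $X$.

\begin{theorem}\label{ThmTrap}
Let $S\subset X$ be a closed submanifold, and let $T\in\cC(S)$.

i) Assume that $S$ lies in a smooth hypersurface $V$ such that $\cO(-V)|_S$ is ample. If $T\in\cA(X)$, then $T\in\cA(V)$.

ii) Assume that $S$ has codimension $\geq 2$ and ample conormal bundle. If $T+\Omega\in\cA(X)$ for some smooth $\Omega\in\cC(X)$, then $T\in\cA(S)$.

iii) Assume that $S$ is a surface with ample conormal bundle. Then $T\in\cA(X)$ if and only if the class of $T$ in $H_2(S,\RR)$ belongs to $N_1(S)$.
\end{theorem}

{\bf Example 1}: Let $S\subset\PP^3$ be a smooth quartic of Picard number less than $20$. Let $B$ be a smooth intersection of $S$ with a quintic, and let $X$ be the blowup of $\PP^3$ along $B$. The strict transform of $S$ is isomorphic to $S$ and has conormal bundle $\cO_S(1)$. Since $h^{1,1}(S)=20$, there is a K\"ahler form $\sigma$ on $S$ whose class is not algebraic. By Theorem \ref{ThmTrap}, $\sigma\wedge[S]$ is not approximable in $X$. Yet every class in $H_2(X,\RR)$ is algebraic.

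\smallskip
The conjecture is not saved by assuming that $-K_X$ is ample, or that $H_2(X,\RR)$ has dimension one.

\begin{theorem}\label{ThmExamples}
i) $HC^+$ for curves is false on a Fano manifold of dimension $5$.

ii) There are a smooth complete intersection $X\subset\PP^{11}$ of dimension $4$ and a current $T\in\cC(X)$ cohomologous to $\omega^3$, such that $T+\Omega$ is not approximable for any smooth $\Omega\in\cC(X)$.
\end{theorem}

In ii), the current $(1-\epsilon)\omega^3+\epsilon T$ is therefore a counterexample for every $0<\epsilon\leq 1$, although $\omega^3$ is an average of linear sections of $X$.

We now state what is true on all projective manifolds.

\begin{theorem}\label{ThmDifference}
Let $X\subset\PP^N$ be a projective manifold of dimension $n\geq 2$. There is a constant $A>0$ such that every $T\in\cC(X)$ with $\{T\}\in N_1(X)$ can be written as
\[
T=T^+-T^-,\qquad T^{\pm}\in\cA(X),\qquad \|T^{\pm}\|\leq A\|T\|.
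\]
\end{theorem}

The condition on $\{T\}$ is clearly necessary. By Theorem \ref{ThmMain}, in general $T^-$ can be chosen neither zero nor smooth.

\subsection{Comparison with previous works}

The statement $HC^+$ is trivial for $p=0$ and $p=n$. Hence Theorem \ref{ThmMain}, together with \cite{De1}, \cite{BH} and \cite{AB}, decides it for all $n$ and $p$.

\begin{corollary}
$HC^+$ holds in bidimension $(p,p)$ on all projective manifolds of dimension $n$ if and only if $p\in\{0,n-1,n\}$.
\end{corollary}

The earlier counterexamples are tropical currents on toric manifolds of dimension at least $4$. Example 1 has dimension $3$, which is the smallest possible.

Demailly \cite[Theorem 13.40]{De2} showed that the Hodge conjecture is equivalent to approximation by cycles with real coefficients of both signs. Such an approximation therefore exists for curves, but it comes with no bound on the degrees. Theorem \ref{ThmDifference} gives this bound. It is the analog, with algebraic curves in place of smooth forms, of the regularization theorem of Dinh and Sibony \cite{DS}. We borrow from that paper the idea of iterating a singular kernel. Approximation of wedge products of $(1,1)$ currents is studied by Coman and Marinescu \cite{CM}; we need only the well-known smooth case, Lemma \ref{LemProduct}.

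The proof of Theorem \ref{ThmTrap} ii) is modelled on that of \cite[Proposition 2]{Tr}. That proposition gives a curve $C$ in a threefold such that, for any smooth positive closed $\Omega$, the current $[C]+\Omega$ is not a limit of smooth positive closed forms. See also Bost, Gillet and Soul\'e \cite[6.3]{BGS}.

\subsection{Applications}

The statement $HC^+$ arose in \cite{De1} from Lelong's problem of describing the extremal rays of the cone of positive closed currents.

\begin{corollary}\label{CorExtremal}
On the rational threefold of Example 1, there is an extremal current in $\cC(X)$ which is not a limit of currents $\lambda_j[C_j]$, with $\lambda_j>0$ and $C_j$ algebraic curves.
\end{corollary}

Counterexamples also arise from entire curves $f:\CC\to X$. By an Ahlfors current of $f$ we mean a closed cluster value, as $r\to\infty$, of the currents $f_*[\{|z|<r\}]$ divided by their masses.

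\begin{corollary}\label{CorAhlfors}
There is an entire curve with bounded derivative in a rational manifold of dimension $5$, none of whose Ahlfors currents is approximable.
\end{corollary}

\subsection{Organization of the paper}

Section 2 contains four lemmas. In Section 3 we prove Theorems \ref{ThmMain} and \ref{ThmTrap} and the applications. Theorem \ref{ThmExamples} is proved in Section 4, and Theorem \ref{ThmDifference} in Section 5. The last section lists some questions that we leave open.

\section{Some preliminary results}

The first lemma is used for Theorem \ref{ThmMain}, and the other three for Theorem \ref{ThmDifference}.

\begin{lemma}\label{LemSurface}
Let $Y$ be a projective manifold of dimension $\geq 3$. There are a smooth surface $S\subset Y$ and a class $\xi\in H^{1,1}(S,\RR)\setminus N^1(S)$ which is orthogonal to $N^1(S)$ and to the image of $H^2(Y,\RR)$.
\end{lemma}
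\begin{proof}
Replacing $Y$ by a smooth linear section, we may assume that $\dim Y=3$. Let $S$ be a very general hypersurface section of large degree $k$. We have an orthogonal decomposition of rational Hodge structures $H^2(S)=H^2(Y)\oplus H_{van}$. The numbers $h^{2,0}(S)$ and $h^{1,1}(S)$ grow like $\frac16k^3\deg Y$ and $\frac23k^3\deg Y$, so $H^{2,0}_{van}\neq 0$ and $H^{1,1}_{van}\neq 0$. The Noether--Lefschetz theorem \cite[Section 3.3]{Vo} says that if $H^{2,0}_{van}\neq 0$ and $S$ is very general, then $H_{van}$ contains no nonzero rational $(1,1)$ class. Hence $N^1(S)\subset H^2(Y,\RR)$, and any nonzero real $\xi\in H^{1,1}_{van}$ has the required properties.
\end{proof}

\begin{lemma}\label{LemProduct}
Let $Z$ be a projective manifold of dimension $m+1$. Let $\Theta_1,\ldots,\Theta_m$ be smooth closed semipositive $(1,1)$ forms with classes in $N^1(Z)$. Then $\Theta_1\wedge\ldots\wedge\Theta_m\in\cA(Z)$.
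\end{lemma}
\begin{proof}
After a small perturbation, the $\Theta_i$ are K\"ahler forms with rational classes. By Tian's theorem \cite{Ti}, each of them is a uniform limit of forms $k^{-1}\Phi^*\omega_{FS}$, where $\Phi$ is a projective embedding. By Crofton's formula, a product of $m$ such forms is a multiple of an average of complete intersection curves.
\end{proof}

\begin{lemma}\label{LemHolder}
Let $F$ be a real closed $(n-1,n-1)$ form on $X$ with Lipschitz coefficients and algebraic class. Then $F=F^+-F^-$ with $F^{\pm}\in\cA(X)$ and $\|F^{\pm}\|\leq A\|F\|_{Lip}$, where $A$ is independent of $F$.
\end{lemma}
\begin{proof}
We may assume that $\|F\|_{Lip}=1$. There is a harmonic $(1,1)$ form $\alpha$ with class in $N^1(X)$ such that $F-\alpha\wedge\omega^{n-2}$ is exact. By the $dd^c$ lemma and the Schauder estimates for the Green operator,
\[
F=\alpha\wedge\omega^{n-2}+dd^cU,
\]
where $U$ is real, and $\|\alpha\|_{C^0}$ and $\|U\|_{C^2}$ are bounded independently of $F$.

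At a given point, the values of the K\"ahler forms cohomologous to $\omega$ fill an open set. Hence their $(n-2)$-th powers span the real $(n-2,n-2)$ forms at this point. By compactness, finitely many such forms $\omega_j$ suffice for all points. So $U=\sum\chi_j\omega_j^{n-2}$, with functions $\chi_j$ bounded in $C^2$. For a large constant $a$ independent of $F$, the forms $a\omega+\alpha$ and $a\omega+dd^c\chi_j$ are strictly positive. Put
\[
F^+=(a\omega+\alpha)\wedge\omega^{n-2}+\sum_j(a\omega+dd^c\chi_j)\wedge\omega_j^{n-2},
\qquad F^-=a\omega^{n-1}+\sum_ja\omega\wedge\omega_j^{n-2}.
\]
Both are in $\cA(X)$, by Lemma \ref{LemProduct} and smoothing of the $\chi_j$.
\end{proof}

Let $\Sigma$ be a compact Riemann surface, not necessarily connected, and let $u:\Sigma\to X$ be a smooth map. Let $\partial u$ and $\db u$ be the complex linear and antilinear parts of $du$. The $2$-forms $e'(u)=(\partial u)^*\omega$ and $e''(u)=-(\db u)^*\omega$ are nonnegative. Their difference is $u^*\omega$, and their sum is the Dirichlet energy density of $u$.

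\begin{lemma}\label{LemAlmost}
Let $T\in\cC(X)$. There are compact Riemann surfaces $\Sigma_j$, smooth maps $u_j:\Sigma_j\to X$ and numbers $c_j>0$ such that
\[
c_j(u_j)_*[\Sigma_j]\rightharpoonup T,\qquad c_j\int e'(u_j)\to\|T\|,\qquad c_j\int e''(u_j)\to 0.
\]
\end{lemma}
\begin{proof}
Embed $X$ isometrically in a Euclidean space. Then $T$ is a normal $2$-cycle, and by Wirtinger's theorem its Euclidean mass $\mathbf M(T)$ equals $\|T\|$. Fix a small $\eta>0$. Let $U$ be the $\eta$-neighborhood of $X$, and let $\Pi:U\to X$ be the nearest point projection. We have $|d\Pi|\leq 1+C\eta$.

a) We first approximate $T$ by polyhedral cycles. By Federer's approximation theorem \cite[4.2.24]{Fe}, there are real polyhedral chains $P_j\rightharpoonup T$, supported within distance $\eta/10$ of $X$, with
\[
\limsup\,(\mathbf M(P_j)+\mathbf M(\partial P_j))\leq\mathbf M(T).
\]
Since mass is lower semicontinuous, $\mathbf M(\partial P_j)\to 0$.

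Write $\partial P_j$ as a positive combination of polygonal loops, without cancellation. A loop shorter than $\eta/10$ bounds a cone in $U$. Cut a longer loop into arcs of length between $\eta/20$ and $\eta/10$, and join the ends of each arc to the nearest points of a fixed finite $\eta/10$-net of $X$. The arc, these two segments and the segment between the two points of the net bound a cone in $U$. We obtain $\partial P_j=\partial Q_j+\gamma_j$, where $Q_j$ is polyhedral, $\gamma_j$ is a cycle of a fixed finite graph, and both have mass at most $C_\eta\mathbf M(\partial P_j)$.

The cycles of this graph which bound polyhedral chains in $U$ form a finite dimensional space containing the $\gamma_j$. On this space, fillings can be chosen linearly. So $\partial P_j$ bounds a polyhedral chain in $U$ whose mass tends to $0$. Subtracting it, we may assume that $\partial P_j=0$.

b) Triangulate the support of $P_j$. The cycles of a finite simplicial complex form a subspace defined over $\mathbb Q$. So after a small perturbation, $P_j=c_jP_j'$ with $P_j'$ an integral cycle and $c_j>0$. Take each oriented triangle of $P_j'$ as many times as its multiplicity, and glue equal sides with opposite orientations in pairs. This gives a closed oriented surface $\Sigma_j$. It has a flat metric with conical points, and hence a complex structure.

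The natural map $\Sigma_j\to U$ is continuous, and is isometric on each triangle. Hence it belongs to $W^{1,2}$ and has energy $\mathbf M(P_j')$. Approximate it closely in $C^0\cap W^{1,2}$ by a smooth map, and compose with $\Pi$. We obtain maps $u_j$ with $c_j(u_j)_*[\Sigma_j]\rightharpoonup\Pi_*T=T$ and
\[
\limsup c_j\int(e'+e'')\leq(1+C\eta)^2\|T\|.
\]
Testing the convergence on $\omega$ gives $c_j\int(e'-e'')\to\|T\|$. We conclude by letting $\eta\to 0$ and taking a diagonal sequence.
\end{proof}

\section{Pull-back of curves by a blowup}

We will use Federer's support theorem \cite[4.1.15]{Fe} in the following form: a positive closed current supported in a submanifold is the direct image of a positive closed current on it. In particular, if such a current of bidimension $(1,1)$ is nonzero, then it has positive degree on every line bundle which is ample on the submanifold.

\begin{proof} (Of Theorem \ref{ThmTrap})

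i) Let $Z_j\rightharpoonup T$ be effective curves. Write $Z_j=Z_j'+Z_j''$, where $Z_j'$ is the sum of the components contained in $V$. After passing to a subsequence, $Z_j''\rightharpoonup T''$ with $0\leq T''\leq T$. So $T''$ is supported in $S$. Since $\{Z_j''\}\cdot\{V\}\geq 0$, we have $\{T''\}\cdot\{V\}\geq 0$. As $\cO(-V)|_S$ is ample, $T''=0$. Therefore $Z_j'\rightharpoonup T$ on $X$. The same holds on $V$, because smooth forms on $V$ extend to $X$.

ii) Let $Z_j\rightharpoonup T+\Omega$ be effective curves. Write $Z_j=Z_j'+Z_j''$, where now $Z_j'$ is the sum of the components contained in $S$. Let $\pi:\widetilde X\to X$ be the blowup along $S$, with exceptional divisor $E$. The assumption means that $\cO(-E)|_E$ is ample. Let $W_j$ be the strict transform of $Z_j''$. It has no component in $E$, so
\begin{equation}\label{EqPositive}
\{W_j\}\cdot\{E\}\geq 0.
\end{equation}
For a small $\epsilon>0$, the class $\pi^*\{\omega\}-\epsilon\{E\}$ is K\"ahler. By (\ref{EqPositive}), the mass of $W_j$ with respect to this class is at most $\|Z_j\|$. Thus we may assume that $W_j\rightharpoonup W\in\cC(\widetilde X)$.

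Outside $E$ we have $W=\pi^*\Omega$. The smooth form $\pi^*\Omega$ has no mass on $E$, so $W_E=W-\pi^*\Omega$ is a positive closed current supported in $E$. Since $\Omega$ has bidegree $(n-1,n-1)$ and $\pi(E)=S$ has dimension at most $n-2$, we have $\int_E\pi^*\Omega=0$. Then (\ref{EqPositive}) gives $\{W_E\}\cdot\{E\}\geq 0$, which forces $W_E=0$. Hence $Z_j''=\pi_*W_j\rightharpoonup\Omega$, and so $Z_j'\rightharpoonup T$. This shows that $T\in\cA(S)$.

iii) Assume that $T\in\cA(X)$. Then $T\in\cA(S)$, by i) with $V=S$ or by ii) with $\Omega=0$. So the class of $T$ lies in $N_1(S)$, which is a closed subspace of $H_2(S,\RR)$. The converse is Demailly's theorem in codimension one \cite[Th\'eor\`eme 1.9]{De1}, applied on $S$.
\end{proof}

\begin{proof} (Of Theorem \ref{ThmMain})
Let $S$ and $\xi$ be as in Lemma \ref{LemSurface}. Let $B\subset S$ be a smooth connected curve cut out by a hypersurface of degree so large that $N_{S/Y}^*\otimes\cO_S(B)$ is ample. Let $X$ be the blowup of $Y$ along $B$. Since $B$ is a divisor in $S$, the strict transform of $S$ is isomorphic to $S$, and we denote it again by $S$. It meets the exceptional divisor along $B$. By \cite[B.6.10]{Fu},
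\[
N_{S/X}^*=N_{S/Y}^*\otimes\cO_S(B),
\]
and this bundle is ample.

The space $H^2(X,\RR)$ is spanned by $H^2(Y,\RR)$ and by the class of the exceptional divisor. The restrictions of these classes to $S$ are orthogonal to $\xi$. Hence the direct image of $\xi$ in $H_2(X,\RR)$ is zero.

Let $C$ be a smooth hyperplane section of $S$. For a small $\epsilon>0$, the class $\{C\}+\epsilon\xi$ contains a K\"ahler form $\sigma$. Put $T=\sigma\wedge[S]$. In $X$ we have $\{T\}=\{C\}$. In $S$ the class of $T$ is $\{C\}+\epsilon\xi$, which is not algebraic, so $T\notin\cA(S)$. Now i) follows from Theorem \ref{ThmTrap} iii), and ii) from Theorem \ref{ThmTrap} ii).
\end{proof}

\begin{proof} (Of Corollary \ref{CorExtremal})
The currents of mass $1$ in $\cC(X)$ form a compact convex set. If all its extreme points were approximable, the Krein--Milman theorem would give $\cC(X)=\cA(X)$, contrary to Example 1.
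\end{proof}

\begin{proof} (Of Corollary \ref{CorAhlfors})
Let $S=\CC^2/\Gamma$ be an abelian surface of Picard number less than $4$, embedded in $\PP^5$. As in the proof of Theorem \ref{ThmMain}, we blow up $\PP^5$ along a curve of $S$ so that the conormal bundle of $S$ becomes ample. For $v\in\CC^2\setminus\{0\}$, let $f_v(z)=zv \bmod\Gamma$. On translation invariant $2$-forms $\alpha$, an Ahlfors current of $f_v$ acts as a positive multiple of $\alpha\mapsto\alpha(v,iv)$. As $v$ varies, these functionals span a subspace of dimension $4$ in $H_2(S,\RR)$. We choose $v$ whose functional is not in $N_1(S)$, and apply Theorem \ref{ThmTrap} iii).
\end{proof}

\section{A Fano manifold and a complete intersection}

\begin{proof} (Of Theorem \ref{ThmExamples})

i) Let $S_0\subset\PP^5$ be a very general intersection of three quadrics. It is a K3 surface of Picard number $1$. Let $X\subset\PP^5\times\PP^2$ be the blowup of $\PP^5$ along $S_0$, with exceptional divisor $V=S_0\times\PP^2$. We have $\cO(-V)=\cO(-2,1)$. Hence $-K_X=\cO(6,0)\otimes\cO(-2V)=\cO(2,2)$ is ample. In particular, every class in $H_2(X,\RR)$ is algebraic.

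Three general cubics define a holomorphic map $S_0\to\PP^2$. Let $S\subset V$ be its graph. Under the isomorphism $S\simeq S_0$ we have $\cO(-V)|_S=\cO_{S_0}(-2+3)$, which is ample. Let $T=\sigma\wedge[S]$, where $\sigma$ is a K\"ahler form on $S$ with non-algebraic class. If $T\in\cA(X)$, then $T\in\cA(V)$ by Theorem \ref{ThmTrap} i). Pushing forward by $V\to S_0$ gives $\sigma\in\cA(S_0)$, a contradiction.

ii) Let $M(x)$ be a general $6\times 8$ matrix of linear forms in $x\in\CC^4$. It has the following two properties.

1) $M(x)$ has rank $6$ outside a finite set $\mathcal E\subset\PP^3$. Indeed, the $6\times 8$ matrices of smaller rank have codimension $3$.

2) For every $y\in\PP^7$, the linear map $x\mapsto M(x)y$ has rank at least $3$. Indeed, the $6\times 4$ matrices of rank at most $2$ have codimension $8$.

Let $I=\{(x,y)\in\PP^3\times\PP^7:\ M(x)y=0\}$. By 2), the projection $I\to\PP^7$ is injective, so $\cO(0,1)$ is ample on $I$. Choose $m\geq 1$ such that $\cO(-1,m)$ is ample on $I$, and put $\Phi(x)=(x_0^m,\ldots,x_3^m)$. Let $S=\{f=0\}\subset\PP^3$ be a very general quartic. It has Picard number $1$, and it does not meet the finite set $\Phi^{-1}(\mathcal E)$.

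In $\PP^{11}$, with coordinates $(x,y)\in\CC^4\times\CC^8$, define $X$ by the seven equations
\[
f(x)+g_0(x,y)=0,\qquad \big(M(\Phi(x))y\big)_i+g_i(x,y)=0\quad(1\leq i\leq 6).
\]
Here the $g_i$ are general forms in the square of the ideal $(y_1,\ldots,y_8)$, of degree $4$ for $i=0$ and of degree $m+1$ otherwise. By Bertini's theorem, $X$ is a smooth complete intersection outside $\{y=0\}$. We have $X\cap\{y=0\}=S$, and by 1) the seven differentials are independent along $S$. So $X$ is a smooth complete intersection of dimension $4$, and
\[
N_{S/X}=\ker\big(M\circ\Phi:\ \cO_S(1)^{8}\to\cO_S(m+1)^{6}\big).
\]
The manifold of lines in $N_{S/X}$ is thus
\[
E=\{(x,y)\in S\times\PP^7:\ M(\Phi(x))y=0\},
\]
and the dual of its tautological line bundle is $\cO(-1,1)$. The $m$-th power of this bundle is the pullback of $\cO(-1,m)$ by the finite map $\Phi\times id:E\to I$. Hence it is ample, which means that $N_{S/X}^*$ is ample.

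Let $T=\sigma\wedge[S]$, where $\sigma$ is a K\"ahler form on $S$ with non-algebraic class. By the Lefschetz hyperplane theorem, $H_2(X,\RR)$ has dimension $1$. So we can scale $\sigma$ to have $\{T\}=\{\omega^3\}$. We conclude by Theorem \ref{ThmTrap} ii).
\end{proof}

\section{The secant map}

In this section we prove Theorem \ref{ThmDifference}. Let $\pi_1,\pi_2:X\times X\to X$ be the projections. We write $(y,x)$ for a point of $X\times X$, and we regard the homogeneous coordinates $x=(x_0,\ldots,x_N)$ as a section of $\cO(1)^{N+1}$ of norm $1$. The function $\varrho=|y\wedge x|$ is at most $1$, and is comparable to the distance from $y$ to $x$. For $\delta\geq 0$ put
\[
\theta=\pi_1^*\omega+\pi_2^*\omega,\qquad k_\delta=\theta+dd^c\log(\varrho^2+\delta^2).
\]
For $\delta>0$ this is a K\"ahler form on $X\times X$. The form $k_0$, which we consider only off the diagonal, is the pullback of the Fubini--Study form by the meromorphic secant map $(y,x)\mapsto[y\wedge x]$. This map is holomorphic on the blowup of the diagonal. In a standard chart of that blowup, $n-1$ coordinates have differentials of size $O(1/\varrho)$, and the others have bounded differentials. Therefore
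\begin{equation}\label{EqKernel}
|k_0^j|\leq C\varrho^{2-2n}\quad(j\leq n),\qquad |\nabla k_0^n|\leq C\varrho^{1-2n}.
\end{equation}
For a smooth $(1,1)$ form $\phi$ and $\delta>0$, we define by integration along the fibers
\[
K_\delta\phi=(\pi_1)_*(k_\delta^n\wedge\pi_2^*\phi),\qquad R\phi=(\pi_1)_*(k_0^n\wedge\pi_2^*\phi).
\]
The first form is smooth and the second is continuous. For $T\in\cC(X)$, we define the positive currents $K_\delta T$ and $RT$ by duality:
\[
\langle K_\delta T,\phi\rangle=\langle T,K_\delta\phi\rangle,\qquad \langle RT,\phi\rangle=\langle T,R\phi\rangle.
\]
The next lemma is of the same kind as the results of \cite{DS}.

\begin{lemma}\label{LemKernel}
Let $T\in\cC(X)$.

i) $K_\delta T\rightharpoonup T+RT$ as $\delta\to 0$.

ii) $RT\in\cC(X)$, and $\{RT\}=n\|T\|\{\omega\}^{n-1}-\{T\}$.

iii) $R^{n+2}T$ is a Lipschitz form, of Lipschitz norm at most $C\|T\|$.
\end{lemma}
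\begin{proof}
i) Let $Q=\varrho^2+\delta^2$, $v=\log\varrho^2$ and $\gamma=\frac{i}{2\pi}\partial v\wedge\db v$. Then
\[
k_\delta=\frac{\varrho^2}{Q}k_0+\frac{\delta^2}{Q}\theta+\frac{\delta^2\varrho^2}{Q^2}\gamma .
\]
Since $\gamma^2=0$ and $|\gamma|\leq C\varrho^{-2}$, it follows from (\ref{EqKernel}) that
\begin{equation}\label{EqKernelBound}
|k_\delta^n|\leq C\varrho^{2-2n}(1+\delta^2Q^{-2}).
\end{equation}
Hence the forms $K_\delta\phi$ are uniformly bounded. By dominated convergence, it suffices to show that $K_\delta\phi(y)\to\phi(y)+R\phi(y)$ at every point $y$.

Take local coordinates near $y$ and a large number $\lambda$. By (\ref{EqKernelBound}), the region $\lambda\delta\leq|x-y|\leq 1/\lambda$ contributes $O(\lambda^{-2})$ to the integral. On the region further from $y$, the form $k_\delta$ converges uniformly to $k_0$. On the region $|x-y|\leq\lambda\delta$ we put $x=y+\delta w$. In the coordinates $(y,w)$ we have, uniformly for $|w|\leq\lambda$,
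\[
\pi_2^*\phi\to\phi(y),\qquad k_\delta\to 2\omega(y)+dd^c\log(1+q_y(w)),
\]
where $q_y$ is a positive definite Hermitian form. So the contribution of this region tends to $\phi(y)\int_{|w|\leq\lambda}(dd^c_w\log(1+q_y(w)))^n$. The last integral tends to $1$ as $\lambda\to\infty$, which proves i).

ii) The current $K_\delta T$ is closed. Since $k_\delta^n$ is cohomologous to $\theta^n$, its class is $n\|T\|\{\omega\}^{n-1}$. Now apply i).

iii) By (\ref{EqKernel}), the kernel of $R$ is bounded in $L^{(n+1)/n}$ in each variable separately. By Young's inequality, $R$ maps measures to $L^{(n+1)/n}$, and maps $L^q$ to $L^{q'}$ when $1/q'=1/q-1/(n+1)\geq 0$. Hence $\|R^{n+1}T\|_{L^\infty}\leq C\|T\|$. By the second estimate in (\ref{E qKernel}), $R$ maps $L^\infty$ continuously to Lipschitz forms.
\end{proof}

The main step is the following result, in which nothing is assumed on $\{T\}$.

\begin{proposition}\label{PropSecant}
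For every $T\in\cC(X)$, the current $T+RT$ is approximable.
\end{proposition}

We will pull back $k_\delta$ to $\Sigma\times X$ by a map $u$ given by Lemma \ref{LemAlmost}. Positivity is lost because $u$ is not holomorphic, but we show that it can be restored at a small cost. Paying for the failure of holomorphy with extra degree is in the spirit of Donaldson \cite{Do}.

\begin{proof} (Of Proposition \ref{PropSecant})
By Lemma \ref{LemKernel} i), it is enough to show that $K_\delta T\in\cA(X)$ for a fixed $\delta>0$. Let $(\Sigma,u,c)=(\Sigma_j,u_j,c_j)$ be as in Lemma \ref{LemAlmost}. We omit the index $j$, and limits are taken as $j\to\infty$. Constants may depend on $\delta$, but not on $j$.

Equip $\Sigma$ with the K\"ahler form $\nu=2\pi(e'+e'')+\nu_0$, where $\nu_0$ is an area form with $c\int\nu_0\leq 1$. Then
\begin{equation}\label{EqNu}
c\int\nu\leq C,\qquad |du|\leq C,\qquad 2\pi|u^*\omega|\leq\nu,\qquad c\int|\db u|^2\nu\to 0 .
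\end{equation}

a) We record some formulas. Let $P$ be a smooth section of a direct sum of copies of a Hermitian holomorphic line bundle, with Chern connection $D=D'+\db$ and Chern form $\vartheta$. For forms with values in this sum, let $\langle\alpha,\beta\rangle=\sum\alpha_l\wedge\overline{\beta_l}$ in a unitary frame. A computation in a normal frame gives
\begin{equation}\label{EqBochner}
\begin{aligned}
\partial|P|^2&=\langle D'P,P\rangle+\langle P,\db P\rangle,\\
i\partial\db|P|^2&=i\langle D'P,D'P\rangle-i\langle\db P,\db P\rangle
+2\,\mathrm{Re}\langle iD'\db P,P\rangle-2\pi|P|^2\vartheta .
\end{aligned}
\end{equation}
The first two terms in the second line are semipositive. With $Q=|P|^2+\delta^2$, put
\[
\Psi(P)=\frac{\delta^2}{Q}\vartheta+\frac{i}{2\pi}\Big(\frac{\langle DP,DP\rangle}{Q}-\frac{\langle DP,P\rangle\wedge\langle P,DP\rangle}{Q^2}\Big).
\]
This form involves only the metric and the connection, so it commutes with pullback by smooth maps. If $P$ is holomorphic, then
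\begin{equation}\label{EqHolomorphic}
\vartheta+dd^c\log Q=\Psi(P)\geq\delta^2Q^{-1}\vartheta .
\end{equation}

b) Let $L=u^*\cO(1)$, with the induced metric and connection. Since $\Sigma$ has dimension one, this connection is the Chern connection of a holomorphic structure on $L$. Its Chern form is $u^*\omega$. Let $s=u^*y$, a smooth section of $L^{N+1}$. Then $|s|=1$, $|Ds|\leq C$ and $|\db s|\leq C|\db u|$.

Let $\Box=\db^*\db$, so that $iD'\db t=-(\Box t)\nu$ for every section $t$. Let $t$ be the smooth solution of
\[
t+\Box t=s,
\]
and put $r=t-s=-\Box t$. In $L^2(\nu)$ we have $\|r\|^2+\|\db t\|^2=(\db t,\db s)$. Hence $\|r\|$ and $\|\db t\|$ are at most $\|\db s\|$. The Bochner--Kodaira identity and (\ref{EqNu}) give $\|D'r\|^2\leq\|\db r\|^2+\|r\|^2$. So $c(\|r\|^2+\|Dr\|^2)\to 0$. By (\ref{EqNu}) and the Cauchy--Schwarz inequality, there is a smooth function $h$ on $\Sigma$ with
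\begin{equation}\label{EqH}
h\geq|\db u|+|r|+|Dr|,\qquad c\int(h+h^2)\nu\to 0 .
\end{equation}
Moreover $|t|\leq 2$. Indeed, at a maximum point of $|t|$, formulas (\ref{EqBochner}) and (\ref{EqNu}) give
\[
0\geq 2\,\mathrm{Re}\langle t-s,t\rangle-|t|^2\geq|t|^2-2|t| .
\]

c) We now work on $\Sigma\times X$, with the product metric. We say that a form is \emph{small} if its components of degree $0$, $1$, $2$ in the differentials of $\Sigma$ are bounded by
\[
C\min(h,1),\qquad Ch,\qquad C(h+h^2)
\]
respectively. There are no components of higher degree. It follows that the product of a small form with a bounded form, or with another small form, is small.

The line bundle $L\boxtimes\cO(1)$ has Chern form $\vartheta=u^*\omega+\omega$. Consider the sections $P_0=s\wedge x$ and $P=t\wedge x$, and the forms
\[
\psi=(u\times id)^*k_\delta=\Psi(P_0),\qquad \Theta_0=\vartheta+dd^c\log(|P|^2+\delta^2).
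\]
The forms $\vartheta$, $P_0$, $P$ and $DP_0$ are bounded. By b), the forms
\[
P-P_0=r\wedge x,\qquad D(P-P_0),\qquad \db P=\db t\wedge x,\qquad D'\db P
\]
are small; for the last one we use $|D'\db t|=|r|$. Hence $\Psi(P)-\Psi(P_0)$ is small. Substitute $D'P=DP-\db P$ in (\ref{EqBochner}). We see that each term of $\Theta_0-\Psi(P)$ contains a factor $\db P$ or $D'\db P$, or a conjugate of these, and that its other factors are sums of bounded and small forms. Therefore $\Theta_0-\psi$ is small.

d) We restore positivity. Let $\psi'$ be the form obtained from $\psi$ by replacing $du$ with $\partial u$ at each point. It is a bounded semipositive $(1,1)$ form, and $\psi-\psi'$ is small. In unitary frames of $T\Sigma$ and $TX$, write the Hermitian matrices of $\Theta_0$ and $\psi'$ as
\[
\begin{pmatrix}a&b^*\\ b&G\end{pmatrix}\quad\mbox{and}\quad
\begin{pmatrix}a_1&b_1^*\\ b_1&G_1\end{pmatrix}.
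\]
Then $|a-a_1|\leq C(h+h^2)$ and $|b-b_1|+|G-G_1|\leq Ch$. The sections $P$ and $P_0$ are holomorphic in $x$ and have norm at most $2$. So by (\ref{EqHolomorphic}), both $G$ and $G_1$ are at least $\delta^2/(4+\delta^2)$ times the identity. Consequently
\[
a-b^*G^{-1}b\geq a_1-b_1^*G_1^{-1}b_1-C_0(h+h^2)\geq-C_0(h+h^2)
\]
for some constant $C_0$. This means that the smooth closed $(1,1)$ form
\[
\Theta=\Theta_0+C_0(h+h^2)\nu
\]
is semipositive. On each component of $\Sigma\times X$, its class is the sum of $\{\omega\}$ and a real multiple of the class of a divisor $\{z\}\times X$. By Lemma \ref{LemProduct}, $\Theta^n$ is approximable. Hence the direct image $T_j$ of $c\,\Theta^n$ in $X$ belongs to $\cA(X)$.

e) The form $\psi$ is bounded and $\Theta-\psi$ is small, so $\Theta^n-\psi^n$ is small. By (\ref{EqH}), for every smooth $(1,1)$ form $\phi$ on $X$,
\[
\langle T_j,\phi\rangle=c\int_{\Sigma\times X}\psi^n\wedge\phi+o(1)=c\int_\Sigma u^*(K_\delta\phi)+o(1).
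\]
Since $K_\delta\phi$ is smooth, the right hand side tends to $\langle T,K_\delta\phi\rangle$. Thus $T_j\rightharpoonup K_\delta T$, and $K_\delta T\in\cA(X)$.
\end{proof}

\begin{proof} (Of Theorem \ref{ThmDifference})
Put $T_l=R^lT$ for $0\leq l\leq n+2$. By Lemma \ref{LemKernel} ii), each $T_l$ is in $\cC(X)$, has algebraic class, and has mass at most $C\|T\|$. As in Chow's moving lemma, we write
\[
T=\sum_{l=0}^{n+1}(-1)^l\,(T_l+RT_l)+(-1)^nT_{n+2}.
\]
By Proposition \ref{PropSecant}, each $T_l+RT_l$ is in $\cA(X)$. By Lemma \ref{LemKernel} iii) and Lemma \ref{LemHolder}, $T_{n+2}$ is a difference of two elements of $\cA(X)$ of mass at most $C\|T\|$. Grouping the terms according to their signs gives $T^+$ and $T^-$.
\end{proof}

\section{Some open questions}

A) Each of our counterexamples has mass on a surface. Is there a projective manifold on which some smooth $T\in\cC(X)$ with algebraic class is not approximable? Our method does not decide this.

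B) Does $HC^+$ for curves hold on abelian varieties? Theorem \ref{ThmTrap} gives no obstruction there, because all normal bundles are nef.

C) Does Theorem \ref{ThmDifference} hold in bidimension $(p,p)$ with $2\leq p\leq n-2$, for currents whose class is a real combination of classes of subvarieties? Step b) in the proof of Proposition \ref{PropSecant} uses that $\Sigma$ has dimension one.

\begin{thebibliography}{99}
\bibitem{AB} K. Adiprasito and F. Babaee, \emph{Convexity of complements of tropical varieties, and approximations of currents}, Math. Ann. 373 (2019); arXiv:1711.02045.
\bibitem{BH} F. Babaee and J. Huh, \emph{A tropical approach to a generalized Hodge conjecture for positive currents}, Duke Math. J. 166 (2017); arXiv:1502.00299.
\bibitem{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).
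\bibitem{CM} D. Coman and G. Marinescu, \emph{On the approximation of positive closed currents on compact K\"ahler manifolds}, arXiv:1302.0292.
\bibitem{De1} J.-P. Demailly, \emph{Courants positifs extr\'emaux et conjecture de Hodge}, Invent. Math. 69 (1982).
\bibitem{De2} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Regularization of currents and entropy}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem{Do} S. K. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. 3 (1993).
\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
\bibitem{Ti} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).
\bibitem{Tr} T. T. Truong, \emph{Pull-back of currents by meromorphic maps}, arXiv preprint, July 2011.
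\bibitem{Vo} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.
\end{thebibliography}

\end{document}
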